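\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MF}{\mathcal{MF}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Metric functionals and the topological characterization\\ of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A postsingularly finite topological entire map is shown to be equivalent to an entire function if and only if it has no Levy cycle. This extends Thurston's characterization of postcritically finite polynomials to all transcendental entire functions, with no restriction on the order of growth, the number of tracts or the number of marked points. The criterion was known for exponential maps, by Hubbard, Schleicher and Shishikura, and for some further families. In the proof, a missing fixed point of the pullback map on Teichm\"uller space is replaced by metric functionals. They single out Teichm\"uller rays along which the map behaves as if its degree were finite.
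\end{abstract}

\section{Introduction}

Thurston's theorem from the early 1980s decides when a postcritically finite branched cover of the sphere is equivalent to a rational map \cite{DH93}. For polynomials, work of Berstein and Levy \cite{Le85} reduces the answer to the absence of one simple obstruction, a Levy cycle. The combinatorial classification of postcritically finite polynomials rests on this, see \cite{BFH92}. The proof iterates a nonexpansive map of a Teichm\"uller space. It needs the degree to be finite, both to make the contraction uniform over compact parts of moduli space and to keep track of short curves. In 2009 Hubbard, Schleicher and Shishikura \cite{HSS09} settled the first transcendental case, that of exponential maps. Whether the same criterion holds for all entire functions is the basic question of transcendental Thurston theory, see the discussions in \cite{HSS09,MPR23,Pr24}.

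This paper answers that question affirmatively. The starting point is the idea behind Karlsson's metric fixed point theorem \cite{K24}: when a map has no fixed point, a metric functional can do the work of one.

By a \emph{Thurston map} we mean a map $f=g_0\circ\psi$ together with a finite set $P\subset\C$ of \emph{marked points}, where
\begin{itemize}
\item $\psi$ is an orientation-preserving homeomorphism of $\C$,
\item $g_0$ is a transcendental entire function,
\item $P$ contains all critical and asymptotic values of $g_0$, and $f(P)\subset P$.
\end{itemize}
These are the postsingularly finite, topologically holomorphic self-maps of the plane of infinite degree and parabolic type. All isotopies fix $P$ pointwise. The map $f$ is \emph{realized} by an entire function $g$ if
\[
\varphi\circ f=g\circ\varphi'
\]
for two isotopic orientation-preserving homeomorphisms $\varphi,\varphi'$ of $\C$.

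A \emph{curve} is a Jordan curve in $\C\setminus P$. It is \emph{essential} if it encloses at least two marked points but not all of them. A \emph{Levy cycle} is a family $(\gamma_i)_{i\in\mathbb{Z}/m}$ of disjoint, pairwise non-isotopic essential curves such that each $\gamma_i$ is isotopic to a component of $f^{-1}(\gamma_{i+1})$ that $f$ maps homeomorphically onto $\gamma_{i+1}$.

\begin{thm}\label{thm:main}
A Thurston map is realized by an entire function if and only if it has no Levy cycle. The entire function is then unique up to affine conjugation.
\end{thm}

The necessity of the condition and the uniqueness are well known. The new part is existence. For $g_0=\exp$ it is the theorem of \cite{HSS09}. Shemyakov \cite{Sh22} extended that method to a class of structurally finite functions. Chen, Jiang and Keen \cite{CJK} gave a criterion in terms of bounded geometry for functions $pe^{r}$ with $p$ and $r$ polynomials. Prochorov \cite{Pr24} treated maps with four marked points on the sphere under an additional condition. Approximation by polynomials was developed by Mukundan, Prochorov and Reinke \cite{MPR23}. To our knowledge the general case has remained open. It includes, for example, the functions of very irregular geometry constructed by Bishop \cite{Bi15}. Meromorphic maps are not treated here.

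\paragraph*{\textsc{Iteration}}

The realizing function corresponds to a fixed point of the pullback map $\sigma$, recalled in section \ref{sec:prelim}, and can be found by iteration:

\begin{cor}\label{cor:iteration}
If $f$ has no Levy cycle, then all orbits of $\sigma$ converge to one point. If $f$ has a Levy cycle, then every orbit eventually leaves each bounded set.
\end{cor}

\paragraph*{\textsc{Prescribed singular orbits}}

As for polynomials, Levy cycles can often be excluded by looking only at the orbits of the marked points:

\begin{cor}\label{cor:portrait}
Suppose that at most one marked point lies on a periodic cycle that contains no critical point of $f$. Then $f$ is realized by an entire function.
\end{cor}

\textbf{Example.} Let $g_0$ be any transcendental entire function whose singular values lie in a finite set $P$. Choose a map $\kappa:P\to P$ and distinct points $z_p\in g_0^{-1}(\kappa(p))$ for $p\in P$. Assume that each cycle of $\kappa$ contains some $p$ with $g_0'(z_p)=0$. Every orientation-preserving homeomorphism $\psi$ with $\psi(p)=z_p$ then yields an entire function, topologically equivalent to $g_0$, whose singular values follow the orbits prescribed by $\kappa$.

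\paragraph*{\textsc{Metric functionals}}

The theorem of \cite{K24} concerns isometric maps of spaces with a conical bicombing and does not apply to $\sigma$ as it stands. We therefore obtain the functionals from the record times of an orbit, as in \cite{K01}. Karlsson combined such functionals with extremal length for self-maps of Teichm\"uller space in \cite{K14}.

The functionals give a fixed Teichm\"uller ray and a fixed measured foliation whose extremal length decays at the maximal rate along the image of the ray. We test $f$ along this ray instead of along an orbit. The quadratic differentials of the foliation then have densities, with respect to the flat metric lifted by $f$, that converge in $L^1$ (Lemma \ref{lem:density}). Their mass cannot spread over more and more sheets of $f$, and this replaces finiteness of the degree. The study of limits of quadratic differentials in rescaled coordinates, which we use in section \ref{sec:limits}, goes back to \cite{HSS09}.

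\section{Metric preliminaries}\label{sec:prelim}

Let $k=|P|$. If $k\le2$, there are no essential curves and the Teichm\"uller space below is a point, so that $f$ is realized. We assume $k\ge3$.

\paragraph*{\textsc{Teichm\"uller space}}

Let $\T$ be the set of orientation-preserving homeomorphisms $\varphi$ of $\C$, modulo isotopy and postcomposition with affine maps. Let $d$ be the Teichm\"uller metric. We think of $X=[\varphi]$ as the plane with marked set $\varphi(P)$, and we use $\varphi$ to transport curves.

Let $Q(X)$ be the space of rational quadratic differentials whose poles are simple and lie in $\varphi(P)\cup\{\infty\}$, with norm $\|q\|=\int|q|$. A nonzero $q$ has \emph{natural coordinates} $x+iy$, in which $q=(dx+i\,dy)^2$. It defines a flat metric, a vertical measured foliation $V(q)$ with transverse measure $|dx|$, and a horizontal one $H(q)=V(-q)$. Let $S(q)$ consist of the marked points, the zeros of $q$ and $\infty$.

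We use the following classical facts, for which see \cite{Ga87,St84,FLP79} and the papers indicated.

\begin{enumerate}
\item[(F1)] The space $\T$ is proper. If $\|q\|=1$, the stretch maps $x+iy\mapsto e^tx+ie^{-t}y$ define a unit speed ray $\rho_q(t)$ from $X$, continuous in $(q,t)$. These rays cover $\T$. Each stretch map is the unique map of least dilatation in its isotopy class. It carries $q$ to a differential $q_t$ of norm one with $V(q_t)=e^tV(q)$ and $H(q_t)=e^{-t}H(q)$.

\item[(F2)] The map $V$ is a homeomorphism from $Q(X)$ onto the space $\MF$ of measured foliations \cite{HM79}. Weighted essential curves are dense in $\MF$, and the intersection number $i$ is continuous. Extremal length satisfies
\[
\Ext_X(V(q))=\|q\|=i(V(q),H(q)).
\]
For an essential curve, $1/\Ext_X$ is the largest modulus of an annulus in its isotopy class, and also the modulus of the family of all curves in that class. For other curves we put $\Ext_X=0$.

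\item[(F3)] We have $\Ext_X(\F)\le e^{2d(X,Y)}\Ext_Y(\F)$ and $i(\F,\mathcal G)^2\le\Ext_X(\F)\Ext_X(\mathcal G)$ \cite{Ke80,GM91}.

\item[(F4)] The number $i(\alpha,V(q))$ is the infimum of $\int|dx|$ over the homotopy class of $\alpha$. It is attained by any curve transverse to $V(q)$. The infimum $\ell_q(\alpha)$ of the flat length satisfies
\[
i(\alpha,V(q))\le\ell_q(\alpha)\le i(\alpha,V(q))+i(\alpha,H(q)).
\]

\item[(F5)] The closed trajectories of $q\ne0$, that is, the closed straight lines avoiding $S(q)$, fill maximal flat cylinders. Their cores are essential and pairwise non-isotopic. Their directions are dense, by \cite{Ma86} applied to a branched cover.
\end{enumerate}

We call $q$ \emph{periodic} if its vertical cylinders have full area. This holds exactly when $V(q)=\sum c_\gamma\gamma$ is a weighted sum of disjoint curves, and then $c_\gamma$ is the width of the cylinder around $\gamma$. A cylinder of width $c$ and modulus $M$ has area $c^2/M$. Hence, for every $Y\in\T$,
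\begin{equation}\label{eq:component}
c_\gamma^2\Ext_Y(\gamma)\le\Ext_Y\Big(\sum c_\gamma\gamma\Big).
\end{equation}

Let $\beta$ be a smooth, positively oriented Jordan curve that avoids the zeros and poles of $q=q(z)\,dz^2$. Write $\ind(q,\beta)$ for the winding number of $q(\beta(s))\beta'(s)^2$. By the argument principle,
\begin{equation}\label{eq:index}
\ind(q,\beta)=2+\#\{\text{zeros inside }\beta\}-\#\{\text{poles inside }\beta\}.
\end{equation}

\paragraph*{\textsc{The pullback map}}

The map $f$ is a covering over $\C\setminus P$, and isotopies lift through $f$. By the measurable Riemann mapping theorem, for every $\varphi$ there are a homeomorphism $\varphi'$ and an entire function $g$ with $\varphi\circ f=g\circ\varphi'$. One sets $\sigma[\varphi]=[\varphi']$. Thus $f$ is realized if and only if $\sigma$ has a fixed point. The iterate $f^j$ is a Thurston map with pullback map $\sigma^j$. See \cite{HSS09,MPR23} for these standard facts.

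Let $g:\sigma^jX\to X$ be the entire function that represents $f^j$, and let $q\in Q(X)$ have norm one. Then $\sigma^j\rho_q(t)$ is obtained from $\sigma^jX$ by applying the stretch of (F1) in the natural coordinates of $g^*q$.

\begin{lem}\label{lem:contract}
We have $d(\sigma X,\sigma Y)<d(X,Y)$ for $X\ne Y$. If some orbit of $\sigma$ has a bounded subsequence, then $\sigma$ has a unique fixed point and all orbits converge to it.
\end{lem}

\begin{proof}
The lift of the stretch map from $X$ to $Y$ has the same dilatation. If the lift were extremal, it would be the stretch map of some $q'\in Q(\sigma X)$. The meromorphic function $g^*q/q'$ would be positive almost everywhere, hence constant. This is impossible because $g^*q$ has infinite area. The second assertion is Edelstein's theorem on strictly distance decreasing maps \cite{Ed62}, since $\T$ is proper.
\end{proof}

\paragraph*{\textsc{Rays from metric functionals}}

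Fix $X_0\in\T$ and put $h_Y=d(\cdot,Y)-d(X_0,Y)$. A \emph{metric functional} is a pointwise limit of such functions. Every sequence $h_{Y_n}$ has a convergent subsequence, by the Arzel\`a--Ascoli theorem.

\begin{prop}\label{prop:rays}
Suppose that $\sigma$ has no fixed point. Then there are $q^{(0)},q^{(1)},\ldots\in Q(X_0)$ of norm one, with rays $\rho_l$ and vertical foliations $\F_l$, such that for all $j,l,m\ge0$ and $t\ge0$,
\begin{align}
\Ext_{\sigma^j\rho_j(t)}(\F_0)&\le e^{-2t},\label{eq:sharp}\\
\Ext_{\sigma^j\rho_l(t)}(\F_m)&\le C_{jlm}\,e^{-2t}.\label{eq:coarse}
\end{align}
\end{prop}

\begin{proof}
Let $Y_n=\sigma^nX_0$, $R_n=d(X_0,Y_n)$ and $\Delta=R_1$. By Lemma \ref{lem:contract} the sequence $R_n$ is unbounded. So there are infinitely many $n$ with $R_n\ge R_m$ for all $m\le n$. Let $n\to\infty$ through these values.

For fixed $l$ we have $d(Y_{n-l},Y_n)\le l\Delta$, so $R_{n-l}\to\infty$. Write $Y_{n-l}=\rho_{q^{(l,n)}}(R_{n-l})$ with $\|q^{(l,n)}\|=1$. After passing to a diagonal subsequence, $q^{(l,n)}\to q^{(l)}$ and $h_{Y_{n-l}}\to h_l$ for every $l$.

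The function $h_{Y_{n-l}}$ equals $-t$ at $\rho_{q^{(l,n)}}(t)$ for $t\le R_{n-l}$. The extremal length of $V(q^{(l,n)})$ at $Y_{n-l}$ is $e^{-2R_{n-l}}$. Using (F3) and passing to the limit, we get
\[
h_l(\rho_l(t))=-t,\qquad \Ext_X(\F_l)\le e^{2h_l(X)}\quad\text{for all }X\in\T.
\]
Next, $d(\sigma^jX,Y_n)-R_n\le d(X,Y_{n-j})-R_{n-j}$ by the choice of $n$. Also $|h_Y-h_{Y'}|\le2d(Y,Y')$. Therefore
\[
h_0(\sigma^jX)\le h_j(X),\qquad |h_l-h_0|\le2l\Delta .
\]
The first of these inequalities gives \eqref{eq:sharp}. Together they give $h_m(\sigma^jX)\le h_l(X)+2(j+l+m)\Delta$, and hence \eqref{eq:coarse}.
\end{proof}

\section{Discs and their lifts}

A \emph{disc} is a closed Jordan domain that contains at least two marked points and has none on its boundary. Write $D\le E$ if $D$ is isotopic to a subset of $E$. Suppose that $i(\partial D,\partial E)=0$. If $D$ and $E$ share a marked point, then $D\le E$ or $E\le D$. If they contain the same marked points, they are isotopic.

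A \emph{lift} of $E$ under $f^j$ is a closed Jordan domain $E'$ bounded by a component of $f^{-j}(\partial E)$. Since $f^j$ is an open map, it sends $E'$ properly onto $E$, with the same degree as on the boundary. The interiors of the lifts are exactly the bounded components of $f^{-j}(\inter E)$. In particular, distinct lifts of $E$ are disjoint.

A disc $E\supset P$ has no lift $E'$. Otherwise the component of $f^{-j}(\C\setminus\inter E)$ that contains $\partial E'$ would be a finite cover of $\C\setminus\inter E$. Its union with $E'$ would be open and closed in $\C$, and $f^j$ would have finite degree.

A \emph{Levy disc} is a disc that is isotopic to a lift of itself of degree one under some iterate of $f$. By the previous remark its boundary is essential. The next lemma is a version of a known observation, compare \cite{BD18}.

\begin{lem}\label{lem:levydisc}
If there is a Levy disc, then there is a Levy cycle.
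\end{lem}

\begin{proof}
Take a Levy disc with the largest possible number of marked points. Let $D_0$ be its isotopic lift of degree one under $f^m$, and put $D_a=f^a(D_0)$. Then $f$ maps $D_a$ homeomorphically onto $D_{a+1}$ for $a<m$, and $D_m$ is isotopic to $D_0$. So all these are Levy discs for $f^m$, with equally many marked points. It suffices to show that their boundaries have intersection number zero. A Levy cycle is then obtained by discarding repetitions.

Suppose that two of the boundaries, $\alpha$ and $\beta$, are in minimal position and meet. Let $\alpha'$ and $\beta'$ be their isotopic lifts of degree one. The map $f^m$ sends $\alpha'\cap\beta'$ injectively into $\alpha\cap\beta$, hence bijectively by minimality. So $\alpha'$ and $\beta'$ are in minimal position, and $f^m$ is injective on their union.

Let $W$ be a thin neighbourhood of $\alpha\cup\beta$ with its holes filled in, and define $W'$ in the same way from $\alpha'\cup\beta'$. Then $W'$ is a lift of $W$ of degree one. A pair of curves in minimal position is unique up to isotopy \cite{FM12}, so $W'$ is isotopic to $W$. Thus $W$ is a Levy disc. It has more marked points than the disc bounded by $\alpha$, since otherwise $\alpha$ would be isotopic to $\partial W$, which misses $\beta$. This contradicts our choice.
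\end{proof}

Both cases of the main proof end with the following criterion.

\begin{prop}\label{prop:criterion}
Let $K\ge1$ be an integer and $J=k(k+K)^k$. Let $\mathcal D$ be a nonempty family of discs whose boundaries have pairwise intersection number zero. Suppose that for every $D\in\mathcal D$ and $1\le j\le J$ there are $E\in\mathcal D$ and a lift $E'$ of $E$ under $f^j$, of degree at most $K$, with $D\le E'$. Then $f$ has a Levy cycle.
\end{prop}

\begin{proof}
Write $D\to_jE$ if $D$ is isotopic to a disc that $f^j$ maps into $\inter E$. Since isotopies lift, this depends only on isotopy classes, and $D\to_jE\to_{j'}G$ implies $D\to_{j+j'}G$. The family $\mathcal D$ has fewer than $k$ isotopy classes. So the hypothesis for $j=1$ gives $D\in\mathcal D$ and $m\le k$ with $D\to_mD$.

Put $L=k+K$ and apply the hypothesis to $D$ with $j=mL$. For a marked point $p\in D$, the point $f^{mL}(p)$ lies in both $D$ and $E$. Hence either $D\le E$, or $E\le D$ and $E$ has fewer marked points. In the second case $E\to_{mL}E$, and we start again with $(E,mL)$ in place of $(D,m)$. This happens at most $k-2$ times, so the exponents stay below $J$. We may therefore assume that $D\subset E$. The component of $f^{-mL}(\inter D)$ containing $p$ then lies in $E'$. So it is bounded and has degree at most $K$.

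Choose a homeomorphism $\theta$ isotopic to the identity such that $F=f^m\circ\theta$ maps $D$ into $\inter D$. Let $U_a$ be the component of $F^{-a}(\inter D)$ containing $p$. Then
\[
\overline{U_a}\subset U_{a+1},\qquad F(U_{a+1})\subset U_a .
\]
By lifting isotopies, $F^L$ is $f^{mL}$ precomposed with a homeomorphism isotopic to the identity. So $U_L$ is bounded and has degree at most $K$ over $D$.

It follows that $\overline{U_{a+1}}$ is a lift of $\overline{U_a}$ under $F$ for $0\le a<L$, and that the product of these $L$ degrees is at most $K$. Fewer than $K$ of the steps have degree greater than one, and fewer than $k$ of them add a marked point. For a step that does neither, $\overline{U_a}$ is a Levy disc. Now apply Lemma \ref{lem:levydisc}.
\end{proof}

\section{Periodic rays}

For maps of finite degree, estimates like the next one are part of Thurston's proof \cite{DH93}, and the case $j=0$ goes back to \cite{Ke80}. Here there may also be infinite strips, and we show that they do not contribute.

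\begin{lem}\label{lem:cylinders}
Let $q\in Q(X_0)$ be periodic of norm one, with vertical cylinders of moduli $M_b$ and cores $\gamma_b$. For every $j\ge0$ and every essential curve $\gamma$,
\[
\limsup_{t\to\infty}\frac{e^{-2t}}{\Ext_{\sigma^j\rho_q(t)}(\gamma)}\le\sum_b\sum_{\gamma'}\frac{M_b}{\deg(f^j:\gamma'\to\gamma_b)},
\]
where $\gamma'$ runs over the closed components of $f^{-j}(\gamma_b)$ that are isotopic to $\gamma$.
\end{lem}

\begin{proof}
Let $g:\sigma^jX_0\to X_0$ represent $f^j$. We work in the flat metric of $g^*q$ and write $|\cdot|$ for its area. The conformal structure at time $t$ is obtained by multiplying $x$ by $\lambda=e^{2t}$.

The components of the preimages of the open vertical cylinders are cylinders and infinite vertical strips. They contain no marked points, and their complement is a locally finite graph. Let $u$ be the horizontal distance to the boundary on each component, and let $u=0$ on the graph. Then $|du|\le|dx|$ along paths.

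Let $\Gamma$ be the family of curves isotopic to $\gamma$. Curves that are not rectifiable, or that pass through a point of $g^{-1}(S(q))$, have modulus zero and are discarded. Fix a compact arc $I\subset\C$ from a marked point inside $\gamma$ to one outside. Every $\alpha\in\Gamma$ meets $I$. The arc $I$ meets finitely many cylinders and strips, and it meets each strip in a bounded set.

Choose $r>0$ so that the $r$-neighbourhood $N$ of $I$ is relatively compact and no ball of radius $r$ centred on $I$ contains an essential curve. Fix $\epsilon>0$ and $L>1$. In each strip that meets $I$, take the rectangle of full width that extends a vertical distance $L$ beyond $I$ on both sides. Let $W$ be the union of these rectangles, the cylinders that meet $I$, and $N$. It has finite area.

We split $\Gamma$ into four families and bound their moduli at time $t$. In the first three, the test metric is a constant multiple of the stretched flat metric on the set named.

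(1) The curves with $\int_{\alpha\cap W}|dx|\ge\epsilon$ have length at least $\lambda\epsilon$ in $W$. Their modulus is at most $|W|/(\lambda\epsilon^2)$.

For every other curve $\alpha$, pick $z\in\alpha\cap I$.

(2) If $u(z)\le\epsilon$, then $\alpha$ has an arc of length at least $r$ in $N\cap\{u\le2\epsilon\}$. These curves have modulus at most $\lambda|N\cap\{u\le2\epsilon\}|/r^2$.

(3) Suppose that $u(z)>\epsilon$ and $z$ lies in a strip. Then $\alpha$ cannot leave the rectangle through a vertical side. Being essential, it cannot stay inside either. So it travels a vertical distance $L$ in the rectangle. The rectangles have total area $O(L)$, and these curves have modulus at most $\lambda\,O(1/L)$.

(4) If $u(z)>\epsilon$ and $z$ lies in a cylinder, then $\alpha$ stays in that cylinder and is isotopic to its core. These curves have modulus at most $\lambda$ times the sum in the statement.

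Add the four bounds and divide by $\lambda$. Let $t\to\infty$, then $\epsilon\to0$ and $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:periodic}
If all the differentials $q^{(l)}$ in Proposition \ref{prop:rays} are periodic, then $f$ has a Levy cycle.
\end{prop}

\begin{proof}
Let $\Gamma_l$ be the set of isotopy classes of the cores of the vertical cylinders of $q^{(l)}$. If $\gamma\in\Gamma_l$, then $\Ext_{\rho_0(t)}(\gamma)=O(e^{-2t})$ by \eqref{eq:component} and \eqref{eq:coarse}. Lemma \ref{lem:cylinders} with $j=0$ shows that $\gamma\in\Gamma_0$. Thus $\Gamma_l\subset\Gamma_0$ for all $l$.

Let $c$ be the smallest weight of $\F_0$, and let $B$ be the maximum of $1/\Ext_{X_0}$ on $\Gamma_0$. All vertical cylinders of all $q^{(l)}$ have modulus at most $B$.

Fix $\gamma\in\Gamma_0$ and $j\ge1$. By \eqref{eq:component} and \eqref{eq:sharp}, the sum in Lemma \ref{lem:cylinders} for $q^{(j)}$ is at least $c^2$. Distinct lifts of a disc are disjoint, so each $\gamma_b$ contributes at most one term, and there are fewer than $k$ terms. Hence $\gamma$ is isotopic to a lift under $f^j$ of a curve in $\Gamma_0$, of degree at most $kB/c^2$. This bound does not depend on $j$. Proposition \ref{prop:criterion} therefore applies to the discs bounded by the curves of $\Gamma_0$.
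\end{proof}

\section{Limits of quadratic differentials}\label{sec:limits}

This section proves the following.

\begin{prop}\label{prop:nonperiodic}
Let $q\in Q(X_0)$ have norm one and not be periodic. Put $X_t=\rho_q(t)$, and suppose that
\begin{equation}\label{eq:hyp}
\sup_{t\ge0}\,e^{2t}\Ext_{\sigma^jX_t}(V(q))<\infty\qquad\text{for every }j\ge1.
\end{equation}
Then $f$ has a Levy cycle.
\end{prop}

\paragraph*{\textsc{Flat charts}}

Let $B_r=\{\zeta\in\C:|\zeta|<r\}$. The set $S(q_t)$ has at most $2k-2$ points, and their cone angles add up to at most $4\pi k$. So
\begin{equation}\label{eq:area}
\text{the $r$-neighbourhood of $S(q_t)$ has area at most }2\pi kr^2 .
\end{equation}
At a point $z$ outside this neighbourhood there is a \emph{flat chart}: a holomorphic map $e:B_r\to\C\setminus S(q_t)$ with $e(0)=z$ and $e^*q_t=d\zeta^2$. It is unique up to $\zeta\mapsto-\zeta$.

If $e(\zeta_1)=e(\zeta_2)$ with $\zeta_1\ne\zeta_2$, then either $e(\zeta+\zeta_2-\zeta_1)=e(\zeta)$ or $e(\zeta_1+\zeta_2-\zeta)=e(\zeta)$, wherever both sides are defined. The second identity would give $e$ a critical point. Therefore
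\begin{equation}\label{eq:period}
\text{a flat chart that is not injective on $B_\epsilon$ has a period $b$ with }0<|b|<2\epsilon .
\end{equation}

\begin{lem}\label{lem:times}
There are $\epsilon>0$ and $t_n\to\infty$ such that each $q_{t_n}$ has an injective flat chart defined on $B_\epsilon$.
\end{lem}

\begin{proof}
The points that lie on no closed vertical trajectory form a set of area $a>0$, the same for all $t$. Fix $r$ with $2\pi kr^2\le a/2$, and let $t$ be given. Those of the points that are at distance at least $r$ from $S(q_t)$ form a set $A$ of area at least $a/2$. If the chart at some point of $A$ is injective on $B_{r/10}$, we use the time $t$.

Otherwise, by \eqref{eq:period}, each point of $A$ lies in a non-vertical maximal cylinder of circumference less than $r/5$ and width at least $r$. These cylinders have modulus greater than one. By (F3) their cores have pairwise intersection number zero, and by (F5) there are fewer than $k$ of them. So one of them has area $a'\ge a/2k$. As time increases, its area stays constant and its circumference tends to infinity. At some later time it has modulus one, and it then contains an embedded flat disc of radius $\sqrt{a'}/2$.
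\end{proof}

\paragraph*{\textsc{Densities}}

Fix $j\ge1$. Put $X'_t=\sigma^jX_t$, and let $g_t:X'_t\to X_t$ represent $f^j$. Let $q'_t\in Q(X'_t)$ be the differential with the same vertical foliation as $q_t$, namely $e^tV(q)$. Since $d(X_0,X'_t)\le t+d(X_0,\sigma^jX_0)$, we get from \eqref{eq:hyp} and (F3) a constant $C$ with
\begin{equation}\label{eq:both}
\|q'_t\|=\Ext_{X'_t}(V(q_t))\le C^2,\qquad\Ext_{X'_t}(H(q_t))\le C^2 .
\end{equation}
The function
\[
w_t=q'_t/g_t^*q_t
\]
is holomorphic outside $g_t^{-1}(S(q_t))$. We identify all the planes $X'_t$ with one another by the lifted stretch maps. The area measures $|g_t^*q_t|$ then become a single measure $\mu$, and $|q'_t|=|w_t|\,\mu$.

\begin{lem}\label{lem:density}
As $t\to\infty$, the functions $w_t$ converge in $L^1(\mu)$ to a function $w\ge0$.
\end{lem}

\begin{proof}
We first recall an inequality behind Gardiner's minimal norm property \cite{Ga84}. Let $\xi$ be a square integrable $1$-form on $X'_t$, defined up to sign and continuous off a discrete set. Suppose that $\int_\alpha|\xi|\ge i(\alpha,\mathcal G)$ for all smooth curves $\alpha$ avoiding that set, where $\mathcal G\in\MF$. Then
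\begin{equation}\label{eq:heights}
i(\mathcal G,H(p))\le\int|\xi\wedge\im\sqrt p\,|\qquad\text{for all }p\in Q(X'_t).
\end{equation}
Indeed, if $H(p)$ is a weighted curve, this follows by integrating over the closed horizontal trajectories. Such $p$ are dense by (F2), and both sides are continuous in $p$.

Let $x_t+iy_t=e^tx+ie^{-t}y$ be natural coordinates for $g_t^*q_t$. Write $\sqrt{w_t}=\pm(a_t-ib_t)$ with $a_t,b_t$ real. Up to a common sign,
\[
\re\sqrt{q'_t}=a_t\,dx_t+b_t\,dy_t,\qquad\im\sqrt{q'_t}=a_t\,dy_t-b_t\,dx_t .
\]
Put $\mathcal E(t)=\|q'_t\|=\int(a_t^2+b_t^2)\,d\mu$. For $s>t$ and $\eta=e^{-2(s-t)}$, the form
\[
\xi=e^{t-s}\re\sqrt{q'_s}=a_s\,dx_t+\eta\,b_s\,dy_t
\]
satisfies the assumption of \eqref{eq:heights} with $\mathcal G=e^tV(q)=V(q'_t)$. Taking $p=q'_t$ gives
\[
\mathcal E(t)\le\int\big(|a_sa_t|+\eta|b_sb_t|\big)\,d\mu .
\]
Expanding the squares, we conclude that
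\[
\big\||a_s|-|a_t|\big\|_2^2+\big\|\eta|b_s|-|b_t|\big\|_2^2\le\mathcal E(s)-\mathcal E(t).
\]
So $\mathcal E$ is nondecreasing, and by \eqref{eq:both} it has a finite limit $\mathcal E(\infty)$. Hence $|a_t|$ converges in $L^2(\mu)$. Letting $s\to\infty$ gives $\|b_t\|_2^2\le\mathcal E(\infty)-\mathcal E(t)$, which tends to zero. Since $w_t=(a_t-ib_t)^2$, the lemma follows.
\end{proof}

We record three consequences.

\begin{enumerate}
\item[(a)] $\int|\im w_t|\,d\mu\to0$.
\item[(b)] For every $\epsilon>0$ there is $M$ such that, for large $t$, the set where $|w_t|\notin[1/M,M]$ has $|q'_t|$-area less than $\epsilon$.
\item[(c)] For every $\epsilon>0$ there is $\epsilon'>0$ such that, for large $t$, if $A\subset X_t$ has $|q_t|$-area less than $\epsilon'$, then $g_t^{-1}(A)$ has $|q'_t|$-area less than $\epsilon$.
\end{enumerate}
For (b), note that on the set in question either $w\notin[2/M,M/2]$ or $w\le2|w_t-w|$. For (c), sum $w$ over the fibres of the function representing $f^j$ at time $0$. The result is $|q|$-integrable on $X_0$, and the stretch maps preserve area.

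\paragraph*{\textsc{Frames}}

Take the times $t_n$ of Lemma \ref{lem:times}, and write $X_n,q_n,X'_n,q'_n,g_n,w_n$ for the objects at time $t_n$. Fix a nonprincipal ultrafilter. From now on limits in $n$ are taken along it, and assertions about $n$ are meant for almost all $n$.

A \emph{frame} for $(X_n)$ is a choice of affine coordinate on each $X_n$. In a frame, each marked point has a limit in $\C\cup\{\infty\}$. Let $\Sigma$ be the set of finite limits. Since their norms are bounded, the $q_n$ converge locally uniformly on $\C\setminus\Sigma$ to an integrable differential $q_\infty$. It is therefore rational, with at most simple poles on the sphere. We call the frame \emph{massive} if $q_\infty\ne0$. In that case $|\Sigma|\ge3$.

The \emph{disc of a massive frame} is $D_n=\{|z|\le R\}$, where $R>\max_{z\in\Sigma}|z|$. Its isotopy class does not depend on $R$. It is surrounded by unmarked annuli whose moduli tend to infinity, so
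\begin{equation}\label{eq:short}
\Ext_{X_n}(\partial D_n)\to0 .
\end{equation}
The same definitions apply to $(X'_n,q'_n)$, with limits $\Sigma'$ and $q'_\infty$.

We shall repeatedly use two classical facts. By Koebe's theorem, univalent functions on a fixed domain with prescribed value and nonzero derivative at one point form a compact family. By Hurwitz's theorem, a nonconstant limit of functions that omit the marked points omits their limits.

For example, normalize the charts $e_n$ of Lemma \ref{lem:times} by $e_n(0)=0$ and $e_n'(0)=1$. They converge to a univalent map $e$ with $e^*q_\infty=d\zeta^2$. So \emph{$(X_n)$ has a massive frame}.

\begin{lem}\label{lem:contain}
If $D_n$ is the disc of a massive frame for $(X_n)$, then $D_n\le D'_n$ for the disc $D'_n$ of some massive frame for $(X'_n)$.
\end{lem}

\begin{proof}
Let $\beta$ be a smooth Jordan curve in $\C\setminus\Sigma$ that avoids the zeros of $q_\infty$. In the given frame it defines an isotopy class $\beta_n$. We claim that
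\begin{equation}\label{eq:bounded}
\Ext_{X'_n}(\beta_n)\text{ is bounded.}
\end{equation}
We may assume that $\beta_n$ is essential. The curve $\beta$ has a fixed collar whose $q_n$-width is at least some $\epsilon>0$. By (F4), (F3) and \eqref{eq:both}, every essential curve $\alpha$ satisfies
\[
\epsilon\,i(\beta_n,\alpha)\le\ell_{q_n}(\alpha)\le i(\alpha,V(q_n))+i(\alpha,H(q_n))\le2C\Ext_{X'_n}(\alpha)^{1/2}.
\]
The inequality between the outer terms extends to all $\alpha\in\MF$ by (F2). Take $\alpha=H(p)$, where $p\in Q(X'_n)$ has $V(p)=\beta_n$. Then $i(\beta_n,\alpha)$ and $\Ext_{X'_n}(\alpha)$ both equal $\Ext_{X'_n}(\beta_n)$, and \eqref{eq:bounded} follows.

By (F5) we can choose $\beta$ to be a non-vertical closed trajectory of $q_\infty$. It has index zero, so by \eqref{eq:index} it encloses at least two points of $\Sigma$. Thus $\beta_n$ encloses two marked points $p_1,p_2$ with different limits. The curve $\beta$ is transverse to the vertical foliation of $q_n$. By (F4),
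\[
i(\beta_n,V(q'_n))=i(\beta_n,V(q_n))\to\int_\beta|\re\sqrt{q_\infty}\,|>0 .
\]

By \eqref{eq:bounded} there are univalent maps $v_n$ from a fixed annulus around the unit circle into $X'_n$, omitting the marked points, that send the unit circle to the class $\beta_n$. Choose the frame for $(X'_n)$ in which $v_n(1)=0$ and $v_n'(1)=1$. Then $v_n$ converges to a univalent map into $\C\setminus\Sigma'$. The $q'_n$-length of the image of the unit circle is bounded below, by (F4). So $q'_\infty\ne0$, and the frame is massive. Its disc $D'_n$ contains $p_1$ and $p_2$.

By \eqref{eq:short} for $(X'_n)$, \eqref{eq:bounded} and (F3), the curve $\partial D'_n$ has intersection number zero with the class defined by any fixed curve as in the first paragraph. In particular $i(\partial D'_n,\partial D_n)=0$. It remains to see that every marked point $p_3\in D_n$ lies in $D'_n$.

In the frame for $(X_n)$, choose a curve that encloses the limit of $p_3$ and exactly one of the limits of $p_1$ and $p_2$. If $p_3\notin D'_n$, then the sets of marked points inside this curve and inside $\partial D'_n$ are neither nested nor disjoint. The two curves would then have positive intersection number, a contradiction.
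\end{proof}

\begin{lem}\label{lem:lift}
The disc of a massive frame for $(X'_n)$ is isotopic to a lift under $f^j$, of degree at most $k-2$, of the disc of a massive frame for $(X_n)$.
\end{lem}

\begin{proof}
\emph{Step 1: a chart on which $w_n$ is nearly constant.}
Fix a small closed round disc $Z\subset\C\setminus\Sigma'$ on which $q'_\infty$ has no zero. The $|q'_n|$-area of $Z$ is bounded below. By (b), (c) and \eqref{eq:area}, there are $M$ and $r>0$ such that the set
\[
G_n=\{z\in Z:\ 1/M\le|w_n(z)|\le M,\ \operatorname{dist}(g_n(z),S(q_n))\ge r\}
\]
carries at least half of that area. Hence $\mu(G_n)$ is bounded below.

For $z\in G_n$, the flat chart at $g_n(z)$ lifts through $g_n$ to a map $e_z: B_r\to X'_n$ with $e_z(0)=z$ and $e_z^*g_n^*q_n=d\zeta^2$. The function $w_n\circ e_z$ is holomorphic. On the double cover where $\sqrt{g_n^*q_n}$ is single valued, translation by a fixed $\zeta$ is injective and preserves area. Therefore
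\[
\int_{G_n}\int_{B_r}|\im w_n(e_z(\zeta))|\,|d\zeta|^2\,d\mu(z)\le\pi r^2\int|\im w_n|\,d\mu ,
\]
which tends to zero by (a). So there are $z_n\in G_n$ such that, with $e_n=e_{z_n}$, the imaginary part of $w_n\circ e_n$ tends to zero in $L^1(B_r)$. Since $1/M\le|w_n(z_n)|\le M$, it follows that $w_n\circ e_n$ converges locally uniformly to a constant $c\ne0$. In other words,
\[
e_n^*q'_n\to c\,d\zeta^2 .
\]
Near $Z$ the natural coordinates of $q'_n$ converge to those of $q'_\infty$. Hence $e_n$ converges to a univalent map on some $B_{r_1}$.

\emph{Step 2: the frame for $(X_n)$.}
Let $u_n=g_n\circ e_n$, a flat chart for $q_n$. The $|q'_n|$-area of $e_n(B_{r_1/2})$ is bounded below. By (c), so is the $|q_n|$-area of $u_n(B_{r_1/2})$. If $u_n$ is not injective on $B_\epsilon$, then by \eqref{eq:period} the latter area is at most $2\epsilon r_1$. So $u_n$ is injective on some fixed $B_\epsilon$.

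Choose the frame for $(X_n)$ in which $u_n(0)=0$ and $u_n'(0)=1$. Then $u_n$ converges on $B_\epsilon$ to a univalent map $u$ with $u^*q_\infty=d\zeta^2$, and the frame is massive. On a fixed round disc $B\subset\C\setminus\Sigma$ around $0$, the inverse branches $\phi_n=e_n\circ u_n^{-1}$ of $g_n$ converge to a univalent map $\phi$ with
\begin{equation}\label{eq:model}
\phi^*q'_\infty=c\,q_\infty .
\end{equation}

The singular values of $g_n$ are marked points. So $\phi_n$ can be continued along any fixed path in $\C\setminus\Sigma$, and its continuations omit the marked points of $X'_n$. Apply the theorems of Koebe and Hurwitz along a finite chain of discs. The continuations converge to a continuation of $\phi$ with values in $\C\setminus\Sigma'$, and \eqref{eq:model} persists by the identity theorem.

\emph{Step 3: the lift.}
Take $R$ so large that the circle $\beta=\{|z|=R\}$ encloses $B$, $\Sigma$ and all finite zeros of $q_\infty$. Continue $\phi_n$ along a path inside $\beta$ to a small disc $B'$ centred on $\beta$, and then repeatedly around $\beta$. Distinct branches on $B'$ have disjoint images. By \eqref{eq:model}, the $|q'_n|$-area of each image tends to $|c|\int_{B'}|q_\infty|>0$. Since $\|q'_n\|\le C^2$, the branch returns to itself after a bounded number of turns. We may take the least such number to be a constant $\delta$.

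Thus $\beta$ lifts to a Jordan curve $\beta'_n$ that covers it $\delta$ times. This curve bounds a lift $E'_n$ of the disc of our frame, and $E'_n\supset\phi_n(B)$. By \eqref{eq:model}, $w_n\to c$ uniformly on $\beta'_n$, so
\[
\ind(q'_n,\beta'_n)=\delta\,\ind(q_n,\beta)=\delta\,\ind(q_\infty,\beta).
\]
Since $q_\infty$ has at most a simple pole at $\infty$, we have $q_\infty(z)=O(|z|^{-3})$, and so $\ind(q_\infty,\beta)\le-1$. On the other hand $q'_n$ has at most $k$ finite poles, all simple, so $\ind(q'_n,\beta'_n)\ge2-k$ by \eqref{eq:index}. Therefore
\[
\delta\le k-2 ,
\]
whatever the value of $R$.

It remains to identify $E'_n$. The curves $\beta'_n$ converge uniformly to a closed path in $\C\setminus\Sigma'$ whose $q'_\infty$-length is $\delta|c|^{1/2}\int_\beta|q_\infty|^{1/2}=O(R^{-1/2})$. The flat metric of $q'_\infty$ induces the usual topology on the sphere. So, if $R$ was chosen large enough, $\beta'_n$ lies in a spherical cap that is as small as we wish.

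The set $\phi_n(B)\subset E'_n$ contains a round disc that is independent of $n$ and $R$. Hence the cap must contain $\infty$, and $E'_n$ contains the complement of the cap. Thus $\beta'_n$ winds once around a fixed annulus that surrounds $\Sigma'$. This means that $E'_n$ is isotopic to the disc of the given frame for $(X'_n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonperiodic}]
By \eqref{eq:short} and (F3), the discs of any two massive frames for $(X_n)$ have boundaries with intersection number zero. They are therefore isotopic if they contain the same marked points. For each subset of $P$ that occurs in this way, choose one massive frame, and let $\mathcal D_n$ be the family of their discs. It is finite and nonempty, and it does not depend on $j$.

Let $D_n\in\mathcal D_n$ and $j\ge1$. By Lemmas \ref{lem:contain} and \ref{lem:lift}, for almost all $n$ we have $D_n\le E'_n$, where $E'_n$ is a lift under $f^j$ of a member of $\mathcal D_n$, of degree at most $k$. Choose one $n$ for which this holds for all members of $\mathcal D_n$ and all $j\le k(2k)^k$. Proposition \ref{prop:criterion} with $K=k$ gives a Levy cycle.
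\end{proof}

\section{Proof of the characterization theorem}

Suppose that $f$ is not realized. Then $\sigma$ has no fixed point, and Proposition \ref{prop:rays} provides the differentials $q^{(l)}$. If they are all periodic, Proposition \ref{prop:periodic} gives a Levy cycle. If some $q^{(l)}$ is not periodic, then it satisfies \eqref{eq:hyp}, by \eqref{eq:coarse} with $m=l$. In that case Proposition \ref{prop:nonperiodic} gives a Levy cycle.

For the converse we recall the usual argument. Suppose that $f$ is realized and has a Levy cycle. We may assume that $f$ is entire. Some essential curve $\gamma$ is isotopic to a lift $\gamma'$ of itself of degree one under an iterate $f^m$. Take $\gamma$ to be the hyperbolic geodesic in $\C\setminus P$. Then $\gamma'$ has the same length in the covering surface $\C\setminus f^{-m}(P)$. This is a proper subdomain of $\C\setminus P$ by Picard's theorem. By the Schwarz lemma, $\gamma'$ is strictly shorter than $\gamma$ in $\C\setminus P$, which is impossible.

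Finally, two realizations of $f$ give fixed points of $\sigma$, and these coincide by Lemma \ref{lem:contract}. Lifting the isotopy between the two markings shows that the entire functions are affinely conjugate. This completes the proof of Theorem \ref{thm:main}.

Corollary \ref{cor:iteration} follows from the theorem and Lemma \ref{lem:contract}.

For Corollary \ref{cor:portrait}, suppose that there is a Levy cycle, and let $D$ be the disc bounded by one of its curves. An iterate of $f$ maps a disc isotopic to $D$ homeomorphically onto $D$. This iterate permutes the marked points of $D$ and is locally injective at each of them. So at least two marked points lie on periodic cycles without critical points, contrary to the assumption.

\end{document}
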